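\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\M}{\mathcal M}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\td}{tr.deg}

\begin{document}

\title{Frobenius splitting of valuations computing log canonical thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal variety of dimension $n$ over a perfect field whose characteristic exceeds an explicit constant depending only on $n$. We show that a real valuation centered on $X$ locally computes a jumping number of a graded sequence of ideals if and only if its valuation ring is Frobenius split, that is, if and only if it is Abhyankar. In these characteristics, this proves the Jonsson--Musta\c{t}\u{a} conjecture as formulated by Canton. It also shows that valuations computing a positive normalized volume or stability threshold are Abhyankar. The proof deforms a non-Abhyankar valuation along a derivation so that its log discrepancy drops. It uses no resolution of singularities, vanishing theorems or minimal model program.
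\end{abstract}

\maketitle

\section{Introduction}

The log canonical threshold of an ideal on a smooth complex variety is computed by a divisor. For a graded sequence of ideals this fails, and one must allow arbitrary real valuations. Jonsson and Musta\c{t}\u{a} conjectured that a valuation computing such a threshold, or any higher jumping number, is still \emph{Abhyankar} \cite{JM}. For a valuation $\nu$ of a function field $K/k$, with value group $\Gamma_\nu$ and residue field $\kappa_\nu$, this means that
\[
\dim_{\mathbf Q}(\Gamma_\nu\otimes\mathbf Q)+\td\kappa_\nu/k=\td K/k .
\]
In prime characteristic, Datta and Smith recently characterized this condition in terms of Frobenius.

\begin{theorem}\cite[Theorem~1.2]{DS}\label{thm:DS}
For a valuation $\nu$ of a function field $K$ over an $F$-finite field of characteristic $p>0$, the following are equivalent:
\begin{enumerate}[(i)]
\item The valuation ring $\O_\nu$ is Frobenius split.
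\item $\nu$ is Abhyankar.
\item $[\Gamma_\nu:p\Gamma_\nu][\kappa_\nu:\kappa_\nu^p]=[K:K^p]$.
\end{enumerate}
\end{theorem}

One would like to know whether the extremal valuations of birational geometry satisfy these conditions. Canton defined log discrepancies of real valuations in characteristic $p$. He conjectured that on a smooth variety some valuation computing the log canonical threshold of a graded sequence is Abhyankar (the weak version), and indeed that all of them are (the strong version) \cite{Can}. Our main result proves this, for all jumping numbers and on singular varieties as well, when $p$ is larger than
\[
p_0(n):=2^{(n+4)^{n+1}} .
\]

\begin{theorem}[see Section~\ref{sec:thresholds}]\label{thm:main}
Let $X$ be a normal variety of dimension $n$ over a perfect field of characteristic $p>p_0(n)$, and let $\Delta$ be a $\mathbf Q$-divisor such that $K_X+\Delta$ is $\mathbf Q$-Cartier. For a non-trivial real valuation $\nu$ centered on $X$, the following are equivalent:
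\begin{enumerate}[(i)]
\item $\O_\nu$ is Frobenius split.
\item $\nu$ is Abhyankar.
\item On some open set $U\subseteq X$ containing its center, $\nu$ computes a jumping number $\lct^{\fq}(U,\Delta;\fa_\bullet)$ of a graded sequence of ideals (Definition~\ref{def:lct}).
\end{enumerate}
\end{theorem}

On a smooth variety over an algebraically closed field, a finite log canonical threshold of a graded sequence is computed by some valuation \cite[Theorem~C]{Can}. We therefore obtain:

\begin{corollary}
The weak and strong versions of Canton's conjecture hold for smooth varieties of dimension $n$ over algebraically closed fields of characteristic $p>p_0(n)$.
\end{corollary}

The same proof applies to the valuations studied in K-stability. Minimizers of the normalized volume, and valuations computing the stability threshold or the $\alpha$-invariant, are Abhyankar when the invariant is positive and finite (Theorem~\ref{thm:stability}). On smooth varieties we also bound the degree of the functions that define the Frobenius splitting (Theorem~\ref{thm:bounded}).

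In characteristic zero, Xu proved the weak conjecture for log canonical thresholds and the statement on normalized volumes \cite{Xu}; see \cite{BLX} for stability thresholds. These proofs use the minimal model program and Birkar's boundedness of complements \cite{Bir}. The full conjecture in characteristic zero, including the analog of (ii)$\Leftrightarrow$(iii), was recently proved by Bao, Guan, Mi, Sun, Yuan and Zhou \cite{BGMSYZ}. They combine strong openness and Skoda's $L^2$ division theorem with a count in the value semigroup. Our Lemma~\ref{lem:gap} is also a count of values, but the other tools just listed are not available in characteristic $p$ in arbitrary dimension. Resolution of singularities in large characteristic has been reported in \cite{PS}; we do not use it.

Note that $p_0(n)$ is independent of $X$, $\Delta$, $\fq$ and $\fa_\bullet$. Thus Theorem~\ref{thm:main} covers varieties that do not lift to characteristic zero and log canonical pairs that are not $F$-pure. We do not settle the case $p\le p_0(n)$, and we have not tried to optimize $p_0(n)$.

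\subsection{Deformations of valuations}
All these results come from one statement about a finitely generated subring $R\subseteq K$ with its filtration $R_m$ by degree (Theorem~\ref{thm:deform}). Suppose $\nu$ is not Abhyankar and has finite log discrepancy $A(\nu)$. Then for every $\epsilon>0$ there are a valuation $w$ and a number $\sigma>0$ with
\[
A(w)\le A(\nu)-\sigma\qquad\text{and}\qquad w(g)\ge\nu(g)-\epsilon\sigma m\quad\text{for all $m$ and all }g\in R_m .
\]
The log discrepancy drops much faster than the values of functions, so $\nu$ cannot be extremal.

To construct $w$, we write $A(\nu)$ as a supremum over coordinate systems, which is attained exactly when $\O_\nu$ is Frobenius split. If it is not attained, we find a derivation $D$ that is smaller on functions of moderate degree than on $K$. We would like to move $\nu$ along the flow $\exp(TD)$, but this flow does not exist in characteristic $p$. We therefore truncate the exponential and correct it to a ring homomorphism. The correction is controlled by a division theorem on the diagonal, proved with the Cartier operator, whose error terms do not grow with $p$. The hypothesis $p>p_0(n)$ is used only to write down the truncated exponential.

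\subsection{AI disclosure}
This paper, including its proofs, was produced by an AI system.

\subsection{Notation and conventions}
Throughout, $k$ is a perfect field of characteristic $p>0$, and $K/k$ is a function field of transcendence degree $n\geq1$. Valuations are real-valued and trivial on $k$. Given $\nu$, we write $|g|=e^{-\nu(g)}$, and we put $|D|=\sup_{g\ne0}|Dg|/|g|$ for an additive map $D\colon K\to K$. The letter $q$ denotes a power of $p$. Sections~\ref{sec:prelim} and~\ref{sec:frob} are valid for every $p$.

\section{Preliminaries on log discrepancies}\label{sec:prelim}

Fix a separating transcendence basis $x_1,\dots,x_n$ of $K/k$, with dual derivations $\partial_1,\dots,\partial_n$. For $y\in K^n$ put $J(y)=\det(\partial_iy_j)$. We call $y$ a \emph{coordinate system} if $J(y)\neq0$. Equivalently, $y$ is a separating transcendence basis, or a $p$-basis, of $K$.

\begin{definition}\label{def:A}
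For a valuation $\nu$ and a coordinate system $y$, set
\[
A(\nu;y)=\nu(y_1\cdots y_n)-\nu(J(y)),\qquad A(\nu)=\sup_yA(\nu;y).
\]
\end{definition}

This is an additive form of Temkin's K\"ahler seminorm of $dx_1\wedge\dots\wedge dx_n$ \cite{Tem}. The expression
\begin{equation}\label{eq:dlog}
J(y)/(y_1\cdots y_n)=\det(\partial_iy_j/y_j)
\end{equation}
turns products into sums in each variable. Hence the supremum is unchanged if the $y_j$ are restricted to a subring with fraction field $K$.

Let $\Phi\colon K\to K$ be the Cartier operator on top forms, written in the basis $dx_1\wedge\dots\wedge dx_n$, and let $\Phi_q$ be its $(\log_pq)$-th iterate. It is additive and satisfies $\Phi_q(g^qh)=g\Phi_q(h)$. The Cartier operator does not depend on coordinates \cite[Theorem~7.2]{Kat}. This means that for every coordinate system $y$,
\begin{equation}\label{eq:cartier}
\Phi_q\Big(J(y)\sum_{0\le\alpha_i<q}g_\alpha^q\,y^\alpha\Big)=J(y)\,g_{(q-1,\dots,q-1)} .
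\end{equation}

\begin{lemma}\label{lem:norm}
Suppose $A(\nu)<\infty$. Let $y$ be a coordinate system, and put $\eta=A(\nu)-A(\nu;y)$ and $\theta_i=y_i\,\partial/\partial y_i$. Then we have the following:
\begin{enumerate}[(i)]
\item $|\theta_i|\le e^\eta$. In particular, $|D|<\infty$ for every $k$-derivation $D$ of $K$.
\item The projection $\pi_y\colon\sum_{0\le\alpha_i<p}g_\alpha^py^\alpha\mapsto g_0^p$ satisfies $|\pi_y|\le e^{n(p-1)\eta}$.
\item $|\Phi_q(g)|\le e^{(1-1/q)A(\nu)}|g|^{1/q}$ for all $g\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the chain rule, replacing $y_i$ by $g$ multiplies \eqref{eq:dlog} by $\theta_i(g)/g$. This gives (i). Part (ii) follows because $\pi_y=\prod_i(1-\theta_i^{p-1})$.

For (iii), put $h=J(y)/(y_1\cdots y_n)$, so that $|h|\le e^{A(\nu)}$. By \eqref{eq:cartier}, $\Phi(g)=h\,\pi_y(g/h)^{1/p}$. Thus $|\Phi(g)|\le e^{n\eta}|h|^{1-1/p}|g|^{1/p}$. Let $\eta\to0$ and iterate.
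\end{proof}

\begin{proposition}\label{prop:attained}
A valuation $\nu$ is Abhyankar if and only if $A(\nu)=A(\nu;y)$ for some coordinate system $y$. In that case $\pi_y$ is a Frobenius splitting of $\O_\nu$.
\end{proposition}

\begin{proof}
If $A(\nu)=A(\nu;y)$, then $\pi_y(\O_\nu)\subseteq\O_\nu^p$ by Lemma~\ref{lem:norm}(ii). So $\nu$ is Abhyankar by Theorem~\ref{thm:DS}.

Conversely, let $\nu$ be Abhyankar. Choose elements whose values form a basis of $\Gamma_\nu/p\Gamma_\nu$, and units whose residues form a $p$-basis of $\kappa_\nu$. By Theorem~\ref{thm:DS} these are $n$ elements $y_1,\dots,y_n$ in total. By \cite[Lemma~4.4]{DS}, the monomials $y^\alpha$ with $0\le\alpha_i<p$ form a $K^p$-basis of $K$, and $|\sum g_\alpha^py^\alpha|=\max|g_\alpha^py^\alpha|$. Hence $|\theta_i|\le1$. For any coordinate system $z$ we get $A(\nu;y)-A(\nu;z)=\nu(\det(\theta_iz_j/z_j))\ge0$.
\end{proof}

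\subsection{Pairs and jumping numbers}
Let $X$ be a normal variety with function field $K$, and take $K_X=\dv(dx_1\wedge\dots\wedge dx_n)$. Let $K_X+\Delta$ be $\mathbf Q$-Cartier. If $\nu$ is centered on an open set where $r(K_X+\Delta)=\dv(h)$, its \emph{log discrepancy} is
\[
A_{X,\Delta}(\nu)=A(\nu)-\nu(h)/r .
\]
This is independent of $x$, $r$ and $h$.

\begin{remarks}\label{rem:A}\leavevmode
\begin{enumerate}
\item For a prime divisor $E$ over $X$, the coordinates in the proof of Proposition~\ref{prop:attained} give $A(\operatorname{ord}_E)=1+\operatorname{ord}_E(dx_1\wedge\dots\wedge dx_n)$. So $A_{X,\Delta}(\operatorname{ord}_E)$ is the usual log discrepancy.
\item Canton's log discrepancy is the supremum of the numbers $(\nu(g)-q\nu(\Phi_qg))/(q-1)$. By Lemma~\ref{lem:norm}(iii) they are at most $A(\nu)$. For $g=J(y)/(y_1\cdots y_n)$, which is fixed by every $\Phi_q$, they equal $A(\nu;y)$. So his definition agrees with ours.
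\item If $X$ is smooth, then $A_X\geq0$, as one sees by taking for $y$ \'etale coordinates at the center.
\end{enumerate}
\end{remarks}

\begin{definition}\label{def:lct}
Let $\fq$ be a nonzero ideal on $X$. Let $\fa_\bullet$ be a \emph{graded sequence}, that is, a sequence of ideals, not all zero, with $\fa_l\fa_m\subseteq\fa_{l+m}$. Put $w(\fa_\bullet)=\inf_mw(\fa_m)/m$ and
\[
\lct^{\fq}(X,\Delta;\fa_\bullet)=\inf_w\frac{A_{X,\Delta}(w)+w(\fq)}{w(\fa_\bullet)},
\]
where $w$ runs over the valuations centered on $X$ with $w(\fa_\bullet)>0$. We say $\nu$ \emph{computes} this jumping number if the infimum lies in $(0,\infty)$ and is attained at $\nu$. The log canonical threshold is the case $\fq=\O_X$.
\end{definition}

\section{Degree filtrations in prime characteristic}\label{sec:frob}

\begin{definition}\label{def:chart}
Let $B\subseteq K$ be a finitely generated \'etale $k[x_1,\dots,x_n]$-algebra with fraction field $K$. Let $k'=k(z_1,\dots,z_l)$ with $z_j\in B$, and let $R=k'B$, a localization of $B$. Let $V\subseteq R$ be a finite-dimensional $k'$-subspace that contains $1,x_1,\dots,x_n$ and generates $R$ as a $k'$-algebra. We call $(R,V)$ a \emph{chart over $k'$}. For real $m\ge0$ we put $R_m=V^{\lfloor m\rfloor}$.
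\end{definition}

By generic \'etaleness, any finite subset of $K$ lies in $V$ for some chart. We have $\dim_{k'}R_m=O(m^n)$. If $\nu$ is trivial on $k'$, then elements with distinct values are linearly independent over $k'$. So $\nu$ takes at most $\dim_{k'}R_m$ values on $R_m\setminus\{0\}$. We do not require $\nu$ to be non-negative on $R$.

The next estimate is standard; compare \cite{And,Bli}.

\begin{lemma}\label{lem:degree}
For each chart there is an integer $c\ge1$ such that $\partial_iR_m\subseteq R_{m+c}$ and $\Phi_q(R_m)\subseteq R_{m/q+2c}$ for all $i$, $m$ and $q$.
\end{lemma}

\begin{proof}
By \'etaleness, $\partial_i$ and $\Phi$ preserve $R$. Let $v_1,v_2,\dots$ be a basis of $V$. Choose $c$ such that $R_c$ contains the $\partial_iv_j$, the $\partial_iz_j$, and the finitely many $\Phi(z^\gamma v^\beta)$ with all exponents less than $p$. The first inclusion follows from the Leibniz rule. The $z^\gamma$ span $k'$ over $k'^p$, so taking $p$-th powers out of a monomial gives $\Phi(R_m)\subseteq R_{m/p+c}$. Now iterate.
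\end{proof}

\subsection{Division along the diagonal}\label{ss:division}
In this subsection we fix a chart over $k'$ and a valuation $\nu$, trivial on $k'$, with $A(\nu)<\infty$. We also fix a real number $s\ge3c$ and a coordinate system $f_1,\dots,f_n\in R_s$, and we assume that
\[
\eta:=A(\nu)-A(\nu;f)>0 .
\]
Write $F=f_1\cdots f_n$ and $J=J(f)\in R_{2ns}$. Then $e^{A(\nu)}|F|=e^\eta|J|$.

Let $\mu\colon R\otimes_kR\to R$ be multiplication, and put $\delta g=g\otimes1-1\otimes g$. Let $\M(m,\gamma)$ be the additive group generated by the tensors $a\otimes b$ with $a,b\in R_m$ and $|ab|\le\gamma$. Clearly $\M(m,\gamma)\M(m',\gamma')\subseteq\M(m+m',\gamma\gamma')$.

The following result is in the spirit of the subadditivity and Skoda theorems for test ideals \cite{HY}, and of the use of subadditivity for valuations in \cite{ELS}. Its point is that the loss is a small multiple of $\eta$, however large $p$ may be.

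\begin{proposition}\label{prop:division}
With this notation, we have the following:
\begin{enumerate}[(i)]
\item For every $g\in R_m$, we have $J^2g\in\mu\big(\M(m/2+3ns,\ e^{3\eta}|J^2g|)\big)$.
\item For every $g\in R_m$ there is an identity
\[
\delta g\cdot E=\sum_{i=1}^n\delta f_i\cdot G_i
\]
with $\mu(E)=J^2$, $E\in\M(3ns,\ e^{3\eta}|J|^2)$ and $G_i\in\M(m+3ns,\ e^{3\eta}|J^2g/f_i|)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $I=\ker\mu$. We first find $u\in R\otimes_kR$ with
\[
\mu(u)=J\qquad\text{and}\qquad uI\subseteq(\delta f_1,\dots,\delta f_n).
\]
The diagonal of an \'etale map is open and closed, so there is $u_0$ with $\mu(u_0)=1$ and $u_0I\subseteq(\delta x_1,\dots,\delta x_n)$. Write $u_0\,\delta f_j=\sum_ib_{ij}\,\delta x_i$. Reducing modulo $I^2$ gives $\mu(b_{ij})=\partial_if_j$. By Cramer's rule, $u=u_0\det(b_{ij})$ has the two properties.

As $k$ is perfect, $\Psi=\Phi_q\otimes\Phi_q$ is a well-defined additive endomorphism of $R\otimes_kR$, and $\Psi(Y^qZ)=Y\Psi(Z)$. By Lemmas~\ref{lem:norm} and~\ref{lem:degree},
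\begin{equation}\label{eq:Psi}
\Psi(\M(m,\gamma))\subseteq\M\big(m/q+2c,\ e^{2(1-1/q)A(\nu)}\gamma^{1/q}\big).
\end{equation}
Put $\Theta=\prod_i(\delta f_i)^{q-1}=\sum_{0\le\alpha_i<q}f^\alpha\otimes F^{q-1}f^{-\alpha}$. We claim that
\begin{equation}\label{eq:restriction}
\mu\Psi(\Theta Y)=J\,\Phi_q\big(\mu(Y)/J\big)\qquad\text{for all }Y\in R\otimes_kR .
\end{equation}
It is enough to take $Y=a\otimes b$. Write $b=J\sum_\alpha b_\alpha^qf^\alpha$ with $b_\alpha\in K$. By \eqref{eq:cartier}, $\Phi_q(bF^{q-1}f^{-\alpha})=Jb_\alpha$. So the left side of \eqref{eq:restriction} is $J\sum_\alpha b_\alpha\Phi_q(af^\alpha)=J\Phi_q(ab/J)$, as claimed.

Now let $Z=JF^{q-1}\otimes1$, and for $g\in R_m$ define
\[
E_g=\Psi\big(\Theta\,u\,Z\,(g^{\lfloor q/2\rfloor}\otimes g^{\lceil q/2\rceil})\big).
\]
By \eqref{eq:restriction} and \eqref{eq:cartier}, $\mu(E_g)=J\Phi_q(JF^{q-1}g^q)=J^2g$. The argument of $\Psi$ lies in
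\[
\M\big(q(m/2+2ns)+C,\ C|F^2g|^q\big)
\]
with $C$ independent of $q$. Recall that $e^{2A(\nu)}|F|^2=e^{2\eta}|J|^2$, that $\eta>0$, and that $ns>2c$. So \eqref{eq:Psi} gives $E_g\in\M(m/2+3ns,\,e^{3\eta}|J^2g|)$ for $q\gg0$. This proves (i).

For (ii), take $E=E_1$, which has the required properties for $q\gg0$ by the case $m=0$ of the above. Write $u\,\delta g=\sum_iu_i\,\delta f_i$, with $u_i$ independent of $q$. Then
\[
\delta g\cdot E=\Psi\big((\delta g)^q\,\Theta uZ\big)=\sum_i\delta f_i\cdot G_i,\qquad\text{where }\ G_i=\Psi\Big((\delta g)^{q-1}u_iZ\prod_{j\ne i}(\delta f_j)^{q-1}\Big).
\]
The last argument of $\Psi$ lies in $\M(q(m+2ns)+C,\ C|F^2g/f_i|^q)$ for some $C$ independent of $q$. We conclude by \eqref{eq:Psi} as before.
\end{proof}

\begin{corollary}\label{cor:growth}
Let $\tau$ be a homomorphism from $R$ to a ring with an ultrametric submultiplicative seminorm $\|\cdot\|$. Suppose that $\|\tau g\|\le|g|$ for $g\in R_{9ns}$, and that $\tau J$ is invertible with $\|(\tau J)^{-1}\|\le|J|^{-1}$. Then
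\[
\|\tau g\|\le e^{3\eta}|g|\ \text{ for }g\in R_{12ns},\qquad\|\tau g\|\le e^{2\eta m/s}|g|\ \text{ for all $m$ and }g\in R_m .
\]
\end{corollary}

\begin{proof}
Let $m_j=6ns+3ns\cdot2^j$. Then $m_0=9ns$, $m_1=12ns$ and $m_j/2+3ns=m_{j-1}$. By Proposition~\ref{prop:division}(i) and induction on $j$, we have $\|\tau g\|\le e^{3(2^j-1)\eta}|g|$ on $R_{m_j}$. If $m_{j-1}<m\le m_j$, then $3\cdot2^j\le2m/s$.
\end{proof}

\section{Deforming a non-Abhyankar valuation}\label{sec:deform}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:deform}
Assume $p>p_0(n)$, and let $(R,V)$ be a chart over $k'$. There is a constant $C$, depending only on the chart, with the following property. Let $0<\epsilon\le1$, put $N=C\epsilon^{-n-1}$, and let $\nu$ be a valuation, trivial on $k'$, with $A(\nu)<\infty$. Then at least one of the following holds:
\begin{enumerate}[(a)]
\item $A(\nu)=A(\nu;f)$ for some coordinate system $f_1,\dots,f_n\in R_N$. In particular, $\nu$ is Abhyankar.
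\item There are $\sigma>0$ and a valuation $w$ such that $w=\nu$ on $V$, $A(w)\le A(\nu)-\sigma$, and
\[
\nu(g)-\epsilon\sigma m\le w(g)\le\nu(g)\qquad\text{for all $m$ and all }g\in R_m .
\]
\end{enumerate}
\end{theorem}

Fix a chart and a valuation $\nu$ as in the theorem. For $1\le i\le n$, consider the partial Jacobian $J_i(g_i,\dots,g_n)=\det(\partial_jg_l)_{i\le j,l\le n}$. For $t\ge1$ set
\[
a_i(t)=\max\big\{\nu(g_i\cdots g_n)-\nu(J_i(g_i,\dots,g_n))\ :\ g_l\in R_t\setminus\{0\}\big\}.
\]
The maximum exists because only finitely many values occur, and it is finite because $x_l\in V$. The function $a_i$ is non-decreasing. Since $J_i(g_i,\dots,g_n)=J(x_1,\dots,x_{i-1},g_i,\dots,g_n)$, it has a finite limit $a_i(\infty)$. As after \eqref{eq:dlog}, this limit is the supremum of the same expression over all $g_l\in K^\times$. Put
\[
d_i(t)=a_i(\infty)-a_i(t),\qquad d(t)=d_1(t)=A(\nu)-a_1(t).
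\]
We also put $J_{n+1}=1$ and $a_{n+1}=d_{n+1}=0$. Condition (a) says that $d(N)=0$.

We first show that, as long as $d$ is positive, it cannot decay very quickly at every scale.

\begin{lemma}\label{lem:gap}
For each integer $b\ge1$ there is a constant $C_1\geq1$, depending only on $b$ and the chart, with the following property. If $t_0\ge2^bc$ and $d(C_1t_0^{n+1})>0$, then there is $t\ge t_0$ with $d(t)>0$ and
\[
d(t/2^h)\le2^{(n+2)h}\,d(t)\qquad\text{for }h=1,\dots,b .
\]
\end{lemma}

\begin{proof}
Suppose that $N\geq t_0$, that $d(N)>0$, and that no $t\in[t_0,N]$ satisfies these inequalities. We must bound $N$ by a constant times $t_0^{n+1}$.

Starting from $s_0=N$, and as long as $s_j\geq t_0$, choose $h_j\in\{1,\dots,b\}$ such that $s_{j+1}=s_j/2^{h_j}$ satisfies $d(s_{j+1})>2^{(n+2)h_j}d(s_j)$. The process stops at some $s_r$ with $c\le s_r<t_0$. For $0\le j<r$ let $\gamma_j=d(s_{j+1})-d(s_j)>0$. For $0\le j\le r-2$ let $M_j=2^{(n+1)h_{j+1}}$. Then
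\[
\gamma_{j+1}\ge(2^{(n+2)h_{j+1}}-1)\,d(s_{j+1})\ge M_j\gamma_j .
\]
Hence $\sum_{j<l}(M_j-1)\gamma_j<\gamma_l$ for each $l$. It follows that the sums $\sum_{j\le r-2}m_j\gamma_j$, with integers $0\le m_j<M_j$, are distinct. Their number is
\[
\prod_jM_j=(s_1/s_r)^{n+1}\ge\big(N/(2^bt_0)\big)^{n+1}.
\]

On the other hand, $\gamma_j=a_1(s_j)-a_1(s_{j+1})$. By the definition of $a_1$, this equals $\nu(P_j)-\nu(Q_j)$ for some nonzero $P_j,Q_j\in R_{4ns_j}$. The products $\prod_jP_j^{m_j}Q_j^{M_j-m_j}$ therefore have distinct values. Since $\sum s_j\le2N$, they lie in $R_m$ for $m=2^{(n+1)b}\cdot8nN$. Thus
\[
\big(N/(2^bt_0)\big)^{n+1}\le\dim_{k'}R_m\le C'N^n,
\]
where $C'$ depends only on $b$ and the chart.
\end{proof}

Next we turn a difference between $d_i$ and $d_{i+1}$ into a derivation that is small on functions of moderate degree.

\begin{lemma}\label{lem:derivation}
Let $1\le i\le n$ and $t\ge t'\ge c$. There is a nonzero $k$-derivation $D$ of $K$ such that $D(R_m)\subseteq R_{m+2nt'}$ for all $m$, and
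\[
|Dg|\le e^{d_{i+1}(t')-d_i(t)}\,|D|\,|g|\qquad\text{for }g\in R_t .
\]
\end{lemma}

\begin{proof}
Choose $y_{i+1},\dots,y_n\in R_{t'}$ attaining $a_{i+1}(t')$. Let $Y$ be their product, and put $Dg=J_i(g,y_{i+1},\dots,y_n)$. The degree bound follows from Lemma~\ref{lem:degree}. By the definition of $a_i$,
\begin{equation}\label{eq:upper}
|Dg|\le e^{a_i(t)}|Y||g|\qquad\text{for }g\in R_t .
\end{equation}
The derivation $D$ is a combination of $\partial_i,\dots,\partial_n$, in which $\partial_i$ has coefficient $J_{i+1}(y)\ne0$. Given $g_i,\dots,g_n\in K^\times$, replace the row $(\partial_ig_l)_l$ in $J_i(g)$ by $(Dg_l)_l$ and expand along this row. We get
\[
J_{i+1}(y)\,J_i(g)=\sum_{l=i}^n\pm D(g_l)\,J_{i+1}(g_i,\dots,\widehat{g_l},\dots,g_n).
\]
Dividing by $g_i\cdots g_n$ and taking the supremum gives $e^{a_{i+1}(t')}|Y|\,e^{a_i(\infty)}\le|D|\,e^{a_{i+1}(\infty)}$. Substitute this bound for $|Y|$ into \eqref{eq:upper}.
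\end{proof}

The central step is to integrate such a derivation. The proof corrects an approximate solution to an exact one, as in Elkik's version of Hensel's lemma \cite{Elk}. The element $E$ of Proposition~\ref{prop:division} plays the role of the Jacobian ideal.

\begin{proposition}\label{prop:flow}
Let $s$, $f$ and $\eta$ be as in \S\ref{ss:division}. Let $D$ be a nonzero $k$-derivation of $K$, let $\sigma>0$, and let $\ell$ be an integer with $1\le\ell<p$ and $\ell\sigma\ge9\eta$. Assume that
\[
|D^jg|\le\big(e^{-2\sigma}|D|\big)^j|g|\qquad\text{for }g\in R_{12ns}\text{ and }1\le j\le\ell .
\]
Then there is a valuation $w$ such that $w=\nu$ on $R_{9ns}$, $A(w)\le A(\nu)-\sigma$, and
\[
\nu(g)-2\eta m/s\le w(g)\le\nu(g)\qquad\text{for all $m$ and all }g\in R_m .
\]
\end{proposition}

\begin{proof}
Put $\rho=e^\sigma/|D|$. On $K[[T]]$ consider the submultiplicative seminorms
\[
\Big\|\sum_jc_jT^j\Big\|_M=\max_{j\le M}|c_j|\rho^j .
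\]
We use two elementary facts. If $T$ divides $Y$, then $\|YZ\|_M\le\|Y\|_M\|Z\|_{M-1}$. If $Z(0)\ne0$ and $\|Z\|_M\le|Z(0)|$, then $\|Z^{-1}\|_M\le|Z(0)|^{-1}$, by the geometric series.

\smallskip
\emph{Step 1: an approximate flow and a formal flow.} Since $\ell<p$, we may define a $k$-linear map
\[
\tau_0(g)=\sum_{j=0}^\ell\frac{D^jg}{j!}\,T^j .
\]
For $g\in R_{12ns}$ and $j\leq\ell$ we have $|D^jg|\rho^j\le e^{-j\sigma}|g|$. By the Leibniz rule, $\tau_0(g)\tau_0(h)-\tau_0(gh)$ consists of the terms of $\tau_0(g)\tau_0(h)$ of degree greater than $\ell$. So it is divisible by $T$, and for all $M$ and all $g,h\in R_{12ns}$,
\begin{equation}\label{eq:approx}
\|\tau_0g\|_M\le|g|,\qquad\|\tau_0(g)\tau_0(h)-\tau_0(gh)\|_M\le e^{-\ell\sigma}|gh| .
\end{equation}
As $K$ is finite and separable over $k(f_1,\dots,f_n)$, there is a unique $k$-algebra homomorphism $\tau\colon K\to K[[T]]$ with $\tau g\equiv g \bmod T$ and $\tau f_i=\tau_0f_i$ for all $i$. Its coefficient of $T$ is a derivation that agrees with $D$ on the $f_i$, and so equals $D$.

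\smallskip
\emph{Step 2: convergence.} We prove by induction on $M$ that
\begin{equation}\label{eq:close}
\|\tau g-\tau_0g\|_M\le e^{-3\eta}|g|\qquad\text{for }g\in R_{9ns} .
\end{equation}
This is clear for $M=0$. Assume it for $M-1$. Then $\|\tau g\|_{M-1}\le|g|$ on $R_{9ns}$. In particular $\|(\tau J)^{-1}\|_{M-1}\le|J|^{-1}$, and Corollary~\ref{cor:growth} gives $\|\tau g\|_{M-1}\le e^{3\eta}|g|$ on $R_{12ns}$.

Define a $k$-linear map $P\colon R\otimes_kR\to K[[T]]$ by $P(a\otimes b)=\tau(a)\tau_0(b)$. Then
\[
P\big(\delta h\cdot(a\otimes b)\big)-(\tau h-\tau_0h)P(a\otimes b)=\tau(a)\big(\tau_0(h)\tau_0(b)-\tau_0(hb)\big).
\]
The last factor is divisible by $T$. Hence \eqref{eq:approx} gives, for $h\in R_{12ns}$ and $Z\in\M(12ns,\gamma)$,
\begin{equation}\label{eq:error}
\|P(\delta h\cdot Z)-(\tau h-\tau_0h)P(Z)\|_M\le e^{3\eta-\ell\sigma}|h|\gamma .
\end{equation}
Let $g\in R_{9ns}$, and apply $P$ to the identity $\delta g\cdot E=\sum\delta f_i\cdot G_i$ of Proposition~\ref{prop:division}(ii). Using \eqref{eq:error} on each term, together with $\tau f_i=\tau_0f_i$, we obtain
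\begin{equation}\label{eq:key}
\|(\tau g-\tau_0g)P(E)\|_M\le e^{6\eta-\ell\sigma}|J^2g|\le e^{-3\eta}|J^2g| .
\end{equation}

It remains to divide by $P(E)$, whose constant term is $\mu(E)=J^2$. Write $E=\sum a\otimes b$ with $a,b\in R_{3ns}$ and $|ab|\le e^{3\eta}|J|^2$. Then
\[
P(E)-(\tau J)^2=\sum\tau(a)(\tau_0b-\tau b).
\]
The inductive hypothesis gives $\|P(E)\|_{M-1}\le|J|^2$, and hence $\|P(E)^{-1}\|_{M-1}\le|J|^{-2}$. The series in \eqref{eq:key} is divisible by $T$, so multiplying it by $P(E)^{-1}$ proves \eqref{eq:close} for $M$.

\smallskip
\emph{Step 3: the valuation.} Let $\|\cdot\|=\sup_M\|\cdot\|_M$. This norm is multiplicative on the ring of series where it is finite, because there it is the limit of the Gauss norms of radius $\rho'$ as $\rho'$ increases to $\rho$. By Step 2 and Corollary~\ref{cor:growth},
\[
|g|\le\|\tau g\|\le e^{2\eta m/s}|g|\ \text{ on }R_m,\qquad\|\tau g\|=|g|\ \text{ on }R_{9ns}.
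\]
So $w(g)=-\log\|\tau g\|$ extends from $R$ to a valuation of $K$, which compares with $\nu$ as claimed.

\smallskip
\emph{Step 4: the log discrepancy.} Let $\epsilon'>0$. Choose a coordinate system $y$ with $A(\nu;y)\ge A(\nu)-\epsilon'$, and let $\theta_j=y_j\,\partial/\partial y_j$. By Lemma~\ref{lem:norm}, $|\theta_j|\le e^{\epsilon'}$. Since $D=\sum_j(Dy_j/y_j)\theta_j$, we may renumber the $y_j$ so that $|Dy_1/y_1|\ge e^{-\epsilon'}|D|$.

On $K[[T]]$ let $\xi_1=d/dT$, and for $j\ge2$ let $\xi_j$ be $\theta_j$ applied to the coefficients. For $g_1,\dots,g_n\in R$ put $W(g)=\det(\xi_j\tau g_l)$. The chain rule and the bounds on the $\xi_j$ give
\[
W(g)=\tau(J(g))\,W(x),\qquad\|W(g)\|\le\rho^{-1}e^{(n-1)\epsilon'}\prod_l\|\tau g_l\| .
\]
The constant term of $W(x)$ is $(Dy_1/y_1)\cdot y_1\cdots y_n/J(y)$. Thus $\|W(x)\|\ge e^{-\epsilon'-A(\nu)}|D|$. As $\rho|D|=e^\sigma$, every coordinate system $g$ in $R$ satisfies
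\[
e^{A(w;g)}=\frac{\|\tau J(g)\|}{\prod_l\|\tau g_l\|}\le e^{A(\nu)-\sigma+n\epsilon'} .
\]
Taking the supremum over $g$ and letting $\epsilon'\to0$ gives $A(w)\le A(\nu)-\sigma$.
\end{proof}

We now choose the scales so that the last three results fit together.

\begin{proof}[Proof of Theorem~\ref{thm:deform}]
Define integers by $b_1=0$ and $b_{i+1}=(n+3)b_i+(n+4)^2$, and put $b=b_{n+1}$. Then
\[
b=(n+4)^2\sum_{j=0}^{n-1}(n+3)^j\le(n+4)^{n+1},
\]
so $2^b<p$. Let $t_0=2^{2b+2}c/\epsilon$ and $N=C_1t_0^{n+1}$, with $C_1$ as in Lemma~\ref{lem:gap}. If $d(N)=0$, then (a) holds. Otherwise let $t\ge t_0$ be given by that lemma, and put
\[
t_i=t/2^{b_i},\qquad\sigma=2^{-n-1}d(t)>0 .
\]

Let $i\le n$ be the largest index with $d_i(t_i)\ge2^{1-i}d(t)$. It exists because $i=1$ qualifies. Then $d_{i+1}(t_{i+1})<2^{-i}d(t)$, so $d_i(t_i)-d_{i+1}(t_{i+1})\ge2\sigma$. Lemma~\ref{lem:derivation} provides a nonzero derivation $D$ that raises degrees by at most $2nt_{i+1}$ and satisfies
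\begin{equation}\label{eq:contract}
|Dg|\le e^{-2\sigma}|D||g|\qquad\text{for }g\in R_{t_i} .
\end{equation}
Put
\[
s=t_i/2^{n+4},\qquad\ell=2^{b_{i+1}-b_i-n-1}=2^{(n+2)(b_i+n+4)+n+7}.
\]
Then $\ell\le2^b<p$. Since $b_i+n+4\le b$, we also have $s\ge t_0/2^b\ge3c$. Choose $f_1,\dots,f_n\in R_s$ attaining $a_1(s)$, so that $\eta=d(s)\geq d(t)>0$. By the choice of $t$,
\[
\eta\le2^{(n+2)(b_i+n+4)}d(t)=\ell\sigma/64 .
\]
Moreover $12ns\le t_i/2$ and $2n\ell t_{i+1}\le t_i/2$. Hence $D^j(R_{12ns})\subseteq R_{t_i}$ for $j\le\ell$, and we may iterate \eqref{eq:contract}.

All hypotheses of Proposition~\ref{prop:flow} are now satisfied. The valuation $w$ that it provides satisfies (b), because $V\subseteq R_{9ns}$ and $2\eta/s\le2^{2b+1}\sigma/t_0\le\epsilon\sigma$.
\end{proof}

As a first consequence, $A$ is determined by its values on Abhyankar valuations.

\begin{corollary}\label{cor:dense}
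Assume $p>p_0(n)$. If $A(\nu)<\infty$ and $S\subseteq K$ is finite, there is an Abhyankar valuation $w$ with $w=\nu$ on $S$ and $A(w)\le A(\nu)$. Thus $A$ is the largest lower semicontinuous extension of its restriction to Abhyankar valuations.
\end{corollary}

\begin{proof}
Take a chart over $k$ with $S\subseteq V$. The valuations $w$ with $w=\nu$ on $V$ and $w\le\nu$ on $R$ form a closed subset of a product of compact intervals indexed by $R\setminus\{0\}$. The function $A$ is a supremum of continuous functions, so it attains a minimum on this set. At a minimizer, Theorem~\ref{thm:deform}(b) is impossible.
\end{proof}

\section{Valuations computing thresholds}\label{sec:thresholds}

In this section $p>p_0(n)$, and $(X,\Delta)$ is as in Theorem~\ref{thm:main}. We first pass from degrees to the local ring at the center. This is the reason for allowing a field $k'\neq k$ in Definition~\ref{def:chart}.

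\begin{proposition}\label{prop:extremal}
Let $\nu$ be a non-trivial valuation with center $\zeta\in X$ and $A(\nu)<\infty$. Let $\fq$ be a nonzero ideal on $X$, and let $H$ be a $[0,\infty]$-valued function on the valuations with center $\zeta$. Assume the following:
\begin{enumerate}[(1)]
\item $H(w)\ge\lambda H(\nu)$ whenever $0<\lambda<1$ and $w\ge\lambda\nu$ on $\O_{X,\zeta}$.
\item $A_{X,\Delta}(w)+w(\fq)\ge H(w)$ whenever $H(w)>0$.
\item $A_{X,\Delta}(\nu)+\nu(\fq)=H(\nu)>0$.
\end{enumerate}
Then $\nu$ is Abhyankar.
\end{proposition}

\begin{proof}
Let $\operatorname{Spec}B_0$ be an affine neighborhood of $\zeta$ on which $r(K_X+\Delta)=\dv(h)$. Let $\fp\subset B_0$ be the prime ideal of $\zeta$, let $\fm$ be the maximal ideal of $\O_{X,\zeta}$, and put $\beta=\nu(\fm)>0$. Choose $z_1,\dots,z_l\in B_0$ lifting a transcendence basis of $\kappa(\zeta)/k$, and put $k'=k(z_1,\dots,z_l)$. Then $\nu$ is trivial on $k'$, and $\fp$ generates a maximal ideal of $k'B_0$, whose residue field $\kappa(\zeta)$ is finite over $k'$.

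Choose a chart over $k'$ such that $V$ contains $h$, algebra generators of $B_0$, generators of $\fp$ and of $\fq$, and elements of $B_0$ whose residues span $\kappa(\zeta)$ over $k'$. Then $R_m\cap\O_{X,\zeta}$ surjects onto $\O_{X,\zeta}/\fm^m$ for each integer $m\ge1$.

Suppose $\nu$ is not Abhyankar. For small $\epsilon>0$, let $w$ and $\sigma$ be given by Theorem~\ref{thm:deform}(b). Since $w=\nu$ on $V$, the valuation $w$ has center $\zeta$, and
\[
w(\fm)=\beta,\qquad w(\fq)=\nu(\fq),\qquad A_{X,\Delta}(w)\le A_{X,\Delta}(\nu)-\sigma .
\]
Also $A(w)\ge A(w;x)=A(\nu;x)$, so $\sigma$ is bounded independently of $\epsilon$. Hence $\lambda=1-2\epsilon\sigma/\beta$ is positive when $\epsilon$ is small.

Let $0\ne g\in\fm$ and $m=\lceil\nu(g)/\beta\rceil\le2\nu(g)/\beta$. Write $g=g_0+g_1$ with $g_0\in R_m$ and $g_1\in\fm^m$. Both $\nu(g_1)$ and $w(g_1)$ are at least $m\beta\geq\nu(g)$. Thus $\nu(g_0)\ge\nu(g)$, and
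\[
w(g)\ge\nu(g)-\epsilon\sigma m\ge\lambda\nu(g).
\]
So $w\ge\lambda\nu$ on $\O_{X,\zeta}$. The three hypotheses now give
\[
H(\nu)-\sigma\ge A_{X,\Delta}(w)+w(\fq)\ge H(w)\ge(1-2\epsilon\sigma/\beta)H(\nu).
\]
This is false for $\epsilon<\beta/(2H(\nu))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The equivalence of (i) and (ii) is Theorem~\ref{thm:DS}. If (iii) holds, then Proposition~\ref{prop:extremal} applies on $U$ with $H(w)=\lct^{\fq}(U,\Delta;\fa_\bullet)\cdot w(\fa_\bullet)$, and gives (ii).

Assume (ii). By Proposition~\ref{prop:attained}, $A(\nu)=A(\nu;y)$ for some $y$. Let $U$ be an affine neighborhood of the center on which $r(K_X+\Delta)=\dv(h)$, and put $g=(y_1\cdots y_n/J(y))^r/h$. Choose a nonzero $u\in\O(U)$ such that $gu^r\in\O(U)$ and $\nu(gu^r)>0$. For every $w$ centered on $U$ we have
\[
A_{X,\Delta}(w)+w(u)\ge w(gu^r)/r,
\]
with equality for $w=\nu$. So (iii) holds with $\fq=(u)$ and $\fa_m=(gu^r)^m$.
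\end{proof}

\subsection{Valuations arising in K-stability}
For a valuation $w$ centered at a closed point $\zeta$, put
\[
\vol(w)=\limsup_{m\to\infty}\frac{n!}{m^n}\operatorname{length}\big(\O_{X,\zeta}/\{g: w(g)\ge m\}\big).
\]
Li's normalized volume \cite{Li} is the $n$-th power of $A_{X,\Delta}(w)\vol(w)^{1/n}$.

If $X$ is projective and $L$ is a big line bundle, then $w$ defines a filtration of $H^0(X,mL)$. Let $T_L(w)$ and $S_L(w)$ be the upper limits, as $m\to\infty$, of $1/m$ times the largest jump and $1/m$ times the average jump of this filtration. The infima of $A_{X,\Delta}/T_L$ and $A_{X,\Delta}/S_L$ are the $\alpha$-invariant and the stability threshold, in the valuative form of \cite{BJ}.

\begin{theorem}\label{thm:stability}
Among non-trivial valuations of finite log discrepancy, suppose that $\nu$ minimizes one of the following functions, and that the minimum is positive and finite:
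\begin{enumerate}[(i)]
\item $A_{X,\Delta}\cdot\vol^{1/n}$, on valuations centered at a given closed point.
\item $A_{X,\Delta}/S_L$ or $A_{X,\Delta}/T_L$, where $X$ is projective and $L$ is big.
\end{enumerate}
Then $\nu$ is Abhyankar and $\O_\nu$ is Frobenius split.
\end{theorem}

\begin{proof}
If $w\ge\lambda\nu$ on $\O_{X,\zeta}$, then $\{\nu\ge m\}\subseteq\{w\ge\lambda m\}$ for all $m$. So $\vol^{-1/n}$, $S_L$ and $T_L$ satisfy condition (1) of Proposition~\ref{prop:extremal}. Take $\fq=\O_X$, and let $H$ be the relevant one of these functions multiplied by the minimum.
\end{proof}

\subsection{A uniform degree bound}
In characteristic zero, boundedness of complements shows that the valuations relevant to K-stability are log canonical places of pairs in a bounded family \cite{Xu,BLX}. Since the constant in Theorem~\ref{thm:deform} does not depend on $\nu$, we get a bound of a similar kind in characteristic $p$.

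\begin{theorem}\label{thm:bounded}
Let $X$ be a smooth closed subvariety of an affine space. There is a constant $C_X$ with the following property. Suppose that each $\fa_m$ is generated by polynomials of degree at most $\gamma m$, and that $\nu$ computes $\lambda=\lct(X;\fa_\bullet)$. Then $A(\nu)=A(\nu;f)$ for some polynomials $f_1,\dots,f_n$ of degree at most $C_X(1+\lambda\gamma)^{n+1}$. In particular, $\pi_f$ is a Frobenius splitting of $\O_\nu$.
\end{theorem}

\begin{proof}
Cover $X$ by finitely many principal open sets $\{u_j\ne0\}$ on which $K_X=\dv(h_j)$. Take a chart over $k$ with $R=\O(X)[1/u]$, such that $V$ contains the ambient coordinates, the $u_j$ and the $h_j$. Apply Theorem~\ref{thm:deform} with $\epsilon=1/(1+\lambda\gamma)$.

In case (b), the valuation $w$ is centered on $X$, and $w(\fa_\bullet)\ge\nu(\fa_\bullet)-\epsilon\sigma\gamma$. Hence
\[
A_X(w)\le\lambda\nu(\fa_\bullet)-\sigma<\lambda w(\fa_\bullet).
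\]
This contradicts the definition of $\lambda$ if $w(\fa_\bullet)>0$, and Remark~\ref{rem:A}(3) otherwise.

So (a) holds for some coordinate system in $R_N$. Write its members as $g_i/u^l$, where the $g_i$ are polynomials of degree $O(N)$. Since \eqref{eq:dlog} turns products into sums, the supremum defining $A(\nu)$ is also attained at a tuple chosen from $g_1,\dots,g_n,u$.
\end{proof}

\end{document}
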